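\documentclass[reqno,10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

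\title[Picard numbers of weak log Fano threefolds]{Bounding the Picard numbers of singular weak log Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex $\epsilon$-lc weak log Fano threefold has Picard number $O(\epsilon^{-7})$, and that the exponent $7$ is optimal. The same bound holds for the number of exceptional divisors of log discrepancy at most one. The main new tool is a variant of the canonical bundle formula for conic bundles, which records how large the set of valuations of small log discrepancy in a fiber is.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The ground field is $\C$, and the terminology is that of \cite{KM}. We write $a(E,X,\Delta)$ for the \emph{log} discrepancy of a prime divisor $E$ over a pair $(X,\Delta)$.

\begin{definition}
Let $X$ be a normal projective variety, $\Delta$ an effective $\R$-divisor with $K_X+\Delta$ $\R$-Cartier, and $0<\epsilon\le1$. The pair $(X,\Delta)$ is an \emph{$\epsilon$-lc weak log Fano pair} if $-(K_X+\Delta)$ is nef and big, and $a(E,X,\Delta)\ge\epsilon$ for every prime divisor $E$ on or over $X$.
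\end{definition}

Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $C$ such that every $\epsilon$-lc weak log Fano pair $(X,\Delta)$ of dimension three satisfies
\begin{equation}\label{maineq}
\rho(X)\le \operatorname{rank}\operatorname{Cl}(X)+\#\{E\text{ exceptional over }X\mid a(E,X,\Delta)\le1\}\le \frac{C}{\epsilon^{7}}.
\end{equation}
\end{thm}

The exponent cannot be lowered, by the case $n=3$ of the next statement.

\begin{thm}[=Theorem \ref{example}]\label{lower}
For each $n\ge2$ there is $c_n>0$ such that, for every $\epsilon\in(0,1]$, some $n$-dimensional $\epsilon$-lc weak log Fano pair $(X,\Delta)$ has $\rho(X)\ge c_n\epsilon^{-(2^n-1)}$.
\end{thm}

The problem comes from the Borisov--Alexeev--Borisov conjecture, proved by Birkar \cite{Bir19,Bir21}. It implies that the volume and the Picard number of an $\epsilon$-lc weak log Fano pair are bounded in terms of $\epsilon$ and the dimension. One wants to know how fast these two invariants can grow as $\epsilon\to0$.

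For the volume the answer is now known. Jiang \cite{J} found the exact bound for surfaces, which has order $\epsilon^{-1}$. Jiang and Zou \cite{JZ} obtained the optimal order $\epsilon^{-4}$ for threefolds. Bie, Du and Yu \cite{BDY}, building on a projection method of Jiao \cite{Jiao}, recently obtained the optimal order $\epsilon^{-(2^n-n-1)}$ in dimension $n$.

Less is known about the Picard number. For minimal resolutions of surfaces, Alexeev and Mori \cite{AM} gave a bound of order $\epsilon^{-5}$, and the question that closes \cite{J} asks how large the growth can really be. Bie \cite{Bie1} showed that the optimal exponent for smooth rational $\epsilon$-lc log Calabi--Yau surface pairs is three; see also \cite[Section 2]{Bie2}. To our knowledge, Theorem \ref{main} is the first determination of the optimal exponent for weak log Fano pairs beyond surfaces. We do not compute $C$, and we do not prove an upper bound for $n\ge4$ (see Question \ref{question}).

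The proof counts divisors of log discrepancy at most one over a terminal Mori fiber space $X\to Z$. Suppose that $Z$ is a surface. Then $Z$ is only $(\epsilon^2/4)$-lc, so about $\epsilon^{-6}$ valuations of $Z$ may be involved, and a single one may have far more than $\epsilon^{-1}$ relevant extensions. We must show that the base and the fibers cannot both be large. The extensions of a valuation $w$ of $Z$ form a metric tree, on which the log discrepancy is a convex function $a$. The usual canonical bundle formula concerns the minimum of $a$. We prove in Theorem \ref{odd} that, for suitable small $\theta>0$, the function
$$
w\longmapsto \tfrac12\min_{v_1,v_2}\big(a(v_1)+a(v_2)-\theta\, d(v_1,v_2)\big)
$$
is also the log discrepancy function of an anti-pluricanonical linear system on $Z$. This function bounds the size of the fibers. Where it is negative, the base turns out to be $(\epsilon/8)$-lc, and this gives the required trade-off.

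Reading log discrepancies from the contacts of roots is also the starting point of \cite{Jiao} and \cite[Section 3]{BDY}, where the order $\epsilon^2$ for the base can be found. Our linear systems are built from the classical graphical invariants of binary forms (see \cite{HMSV}); the new point is to use unions of long odd cycles. When $\dim Z\le1$ we combine bounded complements, toroidal models and Dirichlet approximation. That combination is due to Birkar \cite{Bir21,Bir23}, and we make it quantitative in $\epsilon$. The examples come from simplices studied in \cite{LZ} and \cite[Example 6.3]{Amb16}.

\section{Preliminaries}

We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$. The value of $C$ may change from line to line. We put $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$.

\subsection{Reduction to a Mori fiber space}\label{setup}
By \cite[Corollary 1.4.3]{BCHM} we can extract exactly the exceptional divisors counted in (\ref{maineq}). The result is a $\Q$-factorial $\epsilon$-lc weak log Fano pair whose Picard number is the middle term of (\ref{maineq}). So it suffices to bound Picard numbers.

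At the cost of halving $\epsilon$, perturb $\Delta$ to a $\Q$-divisor with $-(K_X+\Delta)$ ample. Extract again, and add to the boundary a general $\Q$-divisor in the anti-log canonical class. After decreasing $\epsilon$ by a bounded factor we reach the following setting, which is fixed until Section \ref{sec:ex}.
\begin{quote}
$\epsilon=1/q$ for an integer $q\ge4$; $Y$ is a $\Q$-factorial terminal threefold of Fano type; $(Y,B)$ is $\epsilon$-lc with $B\ge0$ and $K_Y+B\sim_\Q0$.
\end{quote}
We have to prove that $\rho(Y)\lesssim q^7$.

By \cite{BCHM}, a $K_Y$-MMP ends with a Mori fiber space $X\to Z$, where $X$ is terminal. It is crepant for $K_Y+B$. The base $Z$ is rationally connected by \cite{Zh}, hence rational. Let $\cE$ be the set of prime divisors of $Y$ contracted on $X$. Then
\begin{equation}\label{rho}
\rho(Y)=\rho(Z)+1+\#\cE,
\end{equation}
and every member of $\cE$ has log discrepancy at most one.

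\subsection{Anticanonical functions}
Let $K$ be a function field and $\omega_K$ its space of rational top forms. A \emph{valuation} of $K$ will mean $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal model. It is \emph{integral} if $c\in\Z$. For $0\ne\eta\in\omega_K^{\otimes m}$ and $m\in\Z$, we use the logarithmic order $v(\eta)=c(\ord_E\eta+m)$. By the ramification formula, it is unchanged under finite extensions of $K$.

For $0\ne s\in\omega_K^{\otimes-m}$ with $m>0$, put $a_s(v)=-v(s)/m$. On a normal projective model $V$, the divisor $B_s=\frac1m\Div(s)$ satisfies $K_V+B_s\sim_\Q0$, and $a_s$ is the log discrepancy function of $(V,B_s)$. In particular the log discrepancy function of $(Y,B)$ has this form.

\begin{definition}
An \emph{anticanonical function} is a maximum $\varphi=\max_i a_{s_i}$ of finitely many such functions. Taking powers, we assume that all $s_i$ have the same $m\ge2$. A \emph{member} of $\varphi$ is a nonzero $\C$-linear combination of the $s_i$.
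\end{definition}

\begin{lem}\label{member}
Let $\varphi$ be an anticanonical function with $\varphi(G)\le1$ for every prime divisor $G$ on $V$.

(1) Every member $s$ satisfies $a_s\le\varphi$ and $B_s\ge\sum_G(1-\varphi(G))G\ge0$.

(2) If $s$ is general, then each prime divisor $G\subset V$ has $a_s(G)=\varphi(G)$ or $a_s(G)\ge\frac12$.

(3) If $s$ is general and $\varphi>0$, then $a_s\ge\varphi/2$.
\end{lem}

\begin{proof}
(1) is the ultrametric inequality. On a log resolution of the linear system, $\varphi$ is the log discrepancy function of a simple normal crossing sub-boundary $\Theta$. By Bertini's theorem a general member adds $\frac1mH$ to $\Theta$, where $H$ is smooth and transversal to $\Theta$. This gives (2). If $\varphi>0$, then $\Theta+H$ is sub-lc, so $v(H)\le\varphi(v)$. This gives (3).
\end{proof}

In particular, when $V=\PP^1$ we get
\begin{equation}\label{line}
\sum_{P\in\PP^1}(1-\varphi(P))\le2 .
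\end{equation}

\subsection{The tree of a conic}\label{tree}
We refer to \cite{BR} for the Berkovich line. Let $K$ be the function field of a smooth conic over a function field $L$. Fix a valuation $w$ of $L$ and an extension of $w$ to $\overline L$, and write $K\overline L=\overline L(y)$. For $\alpha\in\overline L$ and $r\in\Q$ put
$$
v_{\alpha,r}\Big(\sum c_i(y-\alpha)^i\Big)=\min_i\,(w(c_i)+ir).
$$
These are the rational points of a metric tree $T_w$, in which $d(v_{\alpha,r},v_{\alpha,r'})=|r-r'|$. Their restrictions to $K$ are exactly the valuations extending $w$. The decomposition group of $w$ acts on them by isometries, with finite orbits. Multiplication by $j>0$ identifies $T_w$ with $T_{jw}$ and multiplies distances by $j$.

Write $s=f(y)\,(dy)^{-m}\eta$ with $\eta\in\omega_L^{\otimes-m}$. Then
\begin{equation}\label{gauss}
a_s(v_{\alpha,r})=r-\tfrac1m\big(v_{\alpha,r}(f)+w(\eta)\big).
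\end{equation}
Suppose that $B_s$ is effective on the conic. It defines a measure $\mu_s$ of total mass $2$ on $\PP^1(\overline L)$. The \emph{mass} of a direction at a point of $T_w$ is the measure of the set of ends lying in that direction. By (\ref{gauss}), the slope of $a_s$ in a direction is one minus its mass. Hence \emph{$a_s$ is convex and $1$-Lipschitz on $T_w$}.

Now let $w=e\ord_G$ be integral. The inertia group of $w$ is $\widehat\Z$. Let $L^w$ be the fixed field of its subgroup of index $e$. This field is henselian, with value group $\Z$ and algebraically closed residue field. So the conic splits over $L^w$, and we take $y$ defined over it. A disc stable under $\operatorname{Gal}(\overline L/L^w)$ contains the average of the conjugates of its center. Therefore the fixed subtree $T_w^0$ consists of the $v_{\alpha,r}$ with $\alpha\in L^w$. We call those with $r\in\Z$ the \emph{vertices}. They make $T^0_w$ a simplicial tree with edges of length one.

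\emph{A point of $T_w$ restricts to an integral valuation of $K$ if and only if it is a vertex.} Indeed, a vertex is $\Z$-valued on $L^w(y)$. Conversely, $L^w$ is obtained from $L$ by unramified extensions and an $e$-th root of an element of value $e$. So a point $v$ which is $\Z$-valued on $K$ is $\Z$-valued on $L^w(y)$. Choose $\alpha\in L^w$ maximizing $r=v(y-\alpha)$. Since the residue field of $L^w$ is algebraically closed, $v=v_{\alpha,r}$.

Finally, the center of the $\operatorname{Gal}(\overline L/L^w)$-orbit of a point $x\in T_w$ is a point $x^0\in T^0_w$. It is the midpoint of two conjugates of $x$. Thus $\varphi(x^0)\le\varphi(x)$ for every convex invariant function $\varphi$.

\subsection{Fibrations over a line}

\begin{lem}\label{cbf}
Let $V\to\PP^1$ be a contraction from a normal projective variety, with fiber class $\Phi$. Let $D\ge0$ satisfy $K_V+D\sim_\Q\beta\Phi$, with $(V,D)$ klt over the generic point. Let $E_i$ be divisors over $V$ lying over distinct points of $\PP^1$, and let $e_i$ be the order of the corresponding fiber along $E_i$. Then
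$$
\sum_i\big(1-a(E_i,V,D)/e_i\big)\le\beta+2 .
$$
\end{lem}

\begin{proof}
The discriminant divisor is effective, and its coefficient at the image of $E_i$ is at least $1-a(E_i,V,D)/e_i$. The moduli part has nonnegative degree by \cite[Theorem 0.2]{Amb04}.
\end{proof}

\section{A canonical bundle formula for diameters}

In this section $K/L$ is as in Section \ref{tree}. We put $a=a_s$, where $B_s$ is effective on the conic.

\begin{lem}\label{count}
Let $w$ be integral and $\delta>0$. Let $\Sigma$ be a nonempty set of vertices of $T_w$, of diameter $\ell$, on which $a\le1$. Suppose that $a\ge\delta$ at every vertex in the convex hull of $\Sigma$. Then $\#\Sigma\le1+3\ell+2/\delta$. If $\delta>\frac12$, the last term can be dropped.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ contains all vertices of its convex hull. Choose a root in $\Sigma$. For any other $v\in\Sigma$, with parent $v'$, let $\mu(v)$ be the mass of the direction from $v'$ to $v$. Convexity gives $1\ge a(v)\ge a(v')+1-\mu(v)$. Hence $\mu(v)\ge a(v')\ge\delta$.

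At each distance from the root, at most three vertices have $\mu(v)>\frac12$. Suppose $\mu(v)\le\frac12$. A child $v''$ of $v$ would satisfy $\mu(v'')\ge a(v)>\frac12\ge\mu(v)$, which is impossible. So these vertices are leaves. The sets of ends attached to them are disjoint, and there are at most $2/\delta$ of them. If $\delta>\frac12$ there are none.
\end{proof}

\begin{lem}\label{lift}
Let $w$ be integral.

(1) For $x\in T^0_w$ and real $J\ge1$, there are an integer $1\le j\le J$ and a vertex of $T_{jw}$ within distance $1/J$ of $jx$.

(2) Suppose that $0\le a\le\ell/16$ on a segment $I\subset T_w$ of length $\ell>0$. Then $jI$ contains a vertex of $T_{jw}$ for $j=2\lceil1/\ell\rceil$.
\end{lem}

\begin{proof}
For (1), write $x=v_{\alpha,r}$ with $\alpha\in L^w$, and apply Dirichlet's theorem to $r$.

For (2), the slopes of $a$ along the middle half of $I$ have absolute value at most $\frac14$. So this half lies in the set $I'$ of points having two directions of mass at least $\frac34$. The set $I'$ is convex. It has no branch point, because the total mass is $2$. Hence it is an interval, and $\operatorname{Gal}(\overline L/L^w)$ acts on it through a group of order at most two. Thus $jI'\subset T^0_{jw}$ for even $j$. The middle half of $jI$ has length at least one, so it contains a vertex.
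\end{proof}

Call $\theta$ \emph{admissible} if $\theta=0$ or $\theta=1/(2h+1)$ for an integer $h\ge1$.

\begin{thm}\label{odd}
Let $\theta$ be admissible, and assume that every atom of $\mu_s$ has mass less than $1-\theta$. Then
$$
a^\theta(w)=\tfrac12\min_{v_1,v_2\in T_w}\big(a(v_1)+a(v_2)-\theta\,d(v_1,v_2)\big)
$$
is an anticanonical function on $L$, and $a^\theta(w)\le a^0(w)=\min_{T_w}a$. The minimum defining $a^\theta(w)$ is attained at the ends of a segment which contains a minimum point of $a$, and along which all slopes of $a$ have absolute value at most $\theta$.
\end{thm}

\begin{proof}
Replacing $s$ by a power, assume that $\theta m\in\Z$. Choose $y$ such that $\mu_s(\infty)=0$, and write
$$
s=c\prod_{i=1}^{2m}(y-\alpha_i)\,(dy)^{-m}\eta .
$$
Let $\Pi$ be the set of permutations of $\{1,\dots,2m\}$ all of whose cycles have length $2h+1$ (length $2$ if $\theta=0$). For $\pi\in\Pi$ put
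$$
I_\pi=c^2\eta^2\prod_{i=1}^{2m}(\alpha_i-\alpha_{\pi(i)}).
$$
Each index occurs exactly twice in the product. It follows that $I_\pi$ is unchanged by fractional linear changes of $y$. Hence $\operatorname{Gal}(\overline L/L)$ permutes the $I_\pi$, and their $j$-th elementary symmetric function $e_j$ lies in $\omega_L^{\otimes-2mj}$. The Newton polygon gives $\min_\pi w(I_\pi)=\min_jw(e_j)/j$. So it is enough to prove that
\begin{equation}\label{invariant}
a^\theta(w)=-\tfrac1{2m}\min_{\pi\in\Pi} w(I_\pi).
\end{equation}

Since all atoms have mass less than one, $a$ has a minimum point $v_0$ on $T_w$. Choose $y$ such that $v_0=v_{0,0}$ and the direction of $\infty$ at $v_0$ has mass zero. Then $a(v_0)=-w(c\eta)/m$, and $w(\alpha_i-\alpha_j)$ is the length of the common part of the rays from $v_0$ to $\alpha_i$ and to $\alpha_j$.

For $x\neq v_0$, let $S(x)$ be the set of those $i$ for which the ray to $\alpha_i$ contains $x$, and let $k(x)=\#S(x)$. Away from finitely many points, the outward slope of $a$ along these rays is $\sigma(x)=1-k(x)/m$. It is nonnegative, so $k(x)\le m$. Integrating over the union of the rays, we get
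$$
-\tfrac1{2m}w(I_\pi)=a(v_0)-\tfrac1{2m}\int n_\pi(x)\,dx,\qquad n_\pi(x)=\#\{i\in S(x)\mid\pi(i)\in S(x)\}.
$$

Delete from $S(x)$ the indices counted by $n_\pi(x)$. What remains has no two consecutive elements of a cycle, so it has at most $m(1-\theta)$ elements. Thus
$$
n_\pi(x)\ge\big(k(x)-m(1-\theta)\big)^+=m(\theta-\sigma(x))^+ .
$$
Any two of the sets $S(x)$ are nested or disjoint, so we can number the roots to make each $S(x)$ an interval. The shift $i\mapsto i+m(1-\theta)$ modulo $2m$ belongs to $\Pi$. Because $k(x)\le m$, it gives equality for all $x$ at once. Therefore the right side of (\ref{invariant}) equals
\begin{equation}\label{integral}
a(v_0)-\tfrac12\int(\theta-\sigma(x))^+\,dx .
\end{equation}

Where $\sigma<\theta$, the mass beyond $x$ lies in $(\frac23,1]$. So this locus consists of at most two segments issuing from $v_0$ in different directions. They are bounded, by the assumption on the atoms. Let $v_1,v_2$ be their far ends, using $v_0$ for a missing segment. Then $\frac12(a(v_1)+a(v_2)-\theta d(v_1,v_2))$ equals (\ref{integral}).

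For arbitrary $v_1,v_2$, let $z$ be the point of $[v_1,v_2]$ nearest to $v_0$. Then
$$
a(v_i)-\theta d(z,v_i)\ge a(v_0)-\int_{[z,v_i]}(\theta-\sigma)^+ .
$$
Adding these two inequalities shows that (\ref{integral}) is the minimum. This proves (\ref{invariant}) and the remaining assertions.
\end{proof}

\begin{cor}\label{conic}
Assume that $a\ge\delta$ on all integral valuations of $K$, where $0<\delta\le\frac14$. Let $0<\theta<\delta$ be admissible, and let $w$ be an integral valuation of $L$.

(1) $a^0(w)\ge\delta^2/4$.

(2) If $\theta\le\delta/32$ and $a^\theta(w)\le0$, then $a^0(w)\ge\delta/8$.

(3) Suppose $a^0(w)\le1$. Then $\{a\le1\}\subset T_w$ has diameter at most $2(1-a^\theta(w))/\theta$. The number of integral extensions of $w$ with $a\le1$ is at most
$$
1+6(1-a^\theta(w))/\theta+2/\delta .
$$
The last term can be dropped if $a^0(w)>\frac12$.
\end{cor}

\begin{proof}
The atoms have mass at most $1-\delta$, so Theorem \ref{odd} applies.

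(1) The function $a$ has a minimum point in $T_w^0$. Lemma \ref{lift}(1) with $J=2/\delta$ gives $\delta\le2a^0(w)/\delta+\delta/2$.

(2) The segment in Theorem \ref{odd} has length at least $2a^0(w)/\theta$. Take a subsegment of length $\ell=a^0(w)/\theta$ containing a minimum point of $a$. On it $a\le2a^0(w)\le\ell/16$. Lemma \ref{lift}(2) gives
$$
\delta\le2a^0(w)(2/\ell+2)=4\theta+4a^0(w).
$$

(3) This follows from the definition of $a^\theta$ and Lemma \ref{count}.
\end{proof}

\section{Bounding the Picard numbers I: $\dim Z=2$}

We begin with two estimates on a Hirzebruch surface $\FF_n\to\PP^1$. Let $b=a_s$, where $B_s$ is effective and $(\FF_n,B_s)$ is $\delta$-lc with $\delta\le\frac14$. A valuation of $\C(\FF_n)$ has \emph{height $e$ over $P$} if it restricts to $e\ord_P$ on $\PP^1$. Let $\cV$ be the set of integral valuations of positive height with $b\le1$, excluding the fibers of $\FF_n$ on which $b>\frac12$.

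\begin{prop}\label{surface}
We have $\#\cV\lesssim\delta^{-3}$.
\end{prop}

\begin{proof}
Choose an admissible $\theta$ with $\delta/3\le\theta<\delta$. Since $B_s\ge0$, we have $b^\theta\le b^0\le1$ at every point of $\PP^1$. So (\ref{line}) applies to both functions.

If $b^0(P)>\frac12$, only height one occurs over $P$. The fiber is excluded, so by Corollary \ref{conic}(3) the point $P$ contributes at most $6(1-b^\theta(P))/\theta$. These contributions add up to $O(\delta^{-1})$.

Let $P$ be one of the remaining points, of which there are at most four. By Corollary \ref{conic}(1), only heights $e\le4\delta^{-2}$ occur. Let $\ell_e$ be the diameter of $\{b\le1\}$ in $T_{e\ord_P}$. Since $b^\theta(P)\ge-1$,
\begin{equation}\label{crude2}
\ell_e\lesssim e/\delta .
\end{equation}
Take a segment of length $\ell\ge16$ in this set, rescale it to height one, and apply Lemma \ref{lift}(2). Some positive multiple of the segment contains a vertex $w'$ with
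\begin{equation}\label{long}
b(w')\le2/\ell+2/e .
\end{equation}
Hence $\min\{\ell_e,e\}\le4/\delta$. By Lemma \ref{count}, height $e$ contributes $O(e/\delta)$ if $e\le4/\delta$, and $O(1/\delta)$ otherwise. The sum is $O(\delta^{-3})$.
\end{proof}

\begin{remark}\label{bie}
A smooth rational surface other than $\PP^2$ has a birational morphism to some $\FF_n$. So, up to the constant, we recover Bie's bound $\rho\lesssim\delta^{-3}$ for smooth rational $\delta$-lc log Calabi--Yau surface pairs \cite{Bie1}.
\end{remark}

\begin{prop}\label{weighted}
Let $\delta=\epsilon^2/8$. Let $g$ be an anticanonical function with $g\le1$ on all curves of $\FF_n$. Assume that every integral valuation $w$ with $g(w)\le0$ has $b(w)\ge\epsilon/16$. Then $\sum_{w\in\cV}g(w)^-\lesssim q^6$.
\end{prop}

\begin{proof}
All members of $g$ are effective, so $g$ is convex and $1$-Lipschitz on each tree. We first show that
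\begin{equation}\label{transfer}
g(w)^-\lesssim qe\qquad\text{for }w\in\cV\text{ of height }e .
\end{equation}
Let $s'$ be a general member of $g$, let $\lambda=\epsilon/32$, and put $\varphi=(1-\lambda)b+\lambda a_{s'}$. This function is defined by a single form with effective divisor. Let $G$ be a horizontal curve. If $a_{s'}(G)\le0$, then $-1\le a_{s'}(G)=g(G)\le0$ by Lemma \ref{member}(2), and so $b(G)\ge\epsilon/16$. Hence $\varphi(G)>0$ in every case, and Theorem \ref{odd} applies to $\varphi$ with $\theta=0$. By (\ref{line}), $\varphi(w)\ge-e$. Thus $g(w)\ge a_{s'}(w)\ge-(e+1)/\lambda$, which proves (\ref{transfer}).

The points with $b^0(P)>\frac12$ carry $O(q^2)$ members of $\cV$, all of height one. They contribute $O(q^3)$.

Fix one of the other points. Let $N_e$ be the number of $w\in\cV$ of height $e$ over it with $g(w)\le0$. The set $\{b\le1,\ g\le0\}$ is convex, and its vertices have $b\ge\epsilon/16$. If we start from a segment in this set, the vertex $w'$ in (\ref{long}) also has $g(w')\le0$. So for $e>64q$ the set has diameter at most $64q$. Lemma \ref{count} and (\ref{crude2}) now give
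$$
N_e\lesssim q^2e\quad\text{for all }e,\qquad N_e\lesssim q\quad\text{for }e>64q .
$$

\textbf{Case 1: $e\le64q$.} By (\ref{transfer}) these heights contribute $\lesssim\sum_e q^2e\cdot qe\lesssim q^6$.

\textbf{Case 2: $64q<e\le(64q)^2$.} These heights contribute $\lesssim\sum_eq\cdot qe\lesssim q^6$.

\textbf{Case 3: $e>(64q)^2$.} We claim that $g(w)>-64q$. Otherwise put $x=(w/e)^0\in T^0_{\ord_P}$. Then $b(x)\le1/e$ and $g(x)\le-64q/e$. Lemma \ref{lift}(1) with $J=e/(64q)$ gives an integral valuation $w'$ with
$$
g(w')\le-\frac{64q}{e}+\frac1J=0,\qquad b(w')\le\frac Je+\frac1J<\frac\epsilon{32}.
$$
This contradicts the assumption. Since only heights $e\lesssim q^4$ occur, this case contributes $\lesssim q^4\cdot q\cdot q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\dim Z=2$]
Let $a$ be the log discrepancy function of $(Y,B)$. Apply Theorem \ref{odd} to the generic fiber of $X\to Z$, and put $g=a^\theta$ with $\theta=1/(32q+1)$.

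Every curve $G\subset Z$ is dominated by a prime divisor of $X$, so $a^0(G)\le1$. Hence all members of $a^0$ are effective on $Z$, and therefore on its minimal resolution $Z'$. If $Z'\ne\PP^2$, choose a birational morphism $Z'\to S=\FF_n$. If $Z'=\PP^2$ and some exceptional divisor has $a^0\le1$, then $B_s$ has multiplicity at least one at its center for every member $s$; let $S=\FF_1$ be the blow-up of that point. In the remaining case put $S=\PP^2$. In all cases $g\le a^0\le1$ on the curves of $S$.

Let $b=a_s$ for a general member $s$ of $a^0$. By Corollary \ref{conic} and Lemma \ref{member}, we have $a^0/2\le b\le a^0$. Thus $(S,B_s)$ is $(\epsilon^2/8)$-lc, and $g(w)\le0$ implies $b(w)\ge\epsilon/16$ for integral $w$.

If $S=\FF_n$, adjunction on the negative section gives $n\le16q^2$. The coefficients of an effective anticanonical $\Q$-divisor add up to at most $n+4$ on $\FF_n$, and to at most $3$ on $\PP^2$. Therefore
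\begin{equation}\label{curves}
\sum_{G\subset S}(1-g(G))\lesssim q^2 .
\end{equation}

Call a curve $G\subset S$ \emph{ordinary} if $a^0(G)>\frac12$. Let $\cV'$ be the set of integral valuations of $\C(Z)$ with $a^0\le1$, other than the $\ord_G$ with $G$ ordinary. We claim that
\begin{equation}\label{total}
\sum_{w\in\cV'}(1+g(w)^-)\lesssim q^6 .
\end{equation}
If $S=\FF_n$, the members of positive height lie in $\cV$, and Propositions \ref{surface} and \ref{weighted} apply to them. Every other member is $e\ord_G$, where $a^0(G)\le\frac12$ and $G$ is a horizontal curve of $\FF_n$ or a curve of $\PP^2$. There are at most six such curves. They have $g(G)\ge-2$ and $e\le4q^2$, so they contribute $O(q^4)$. This proves (\ref{total}).

In particular $\rho(Z)\le\rho(Z')\le2+\#\cV'\lesssim q^6$. It remains to count $\cE$. Each $E\in\cE$ restricts to a member of $\cV'$ or to an ordinary curve. By Corollary \ref{conic}(3), a member $w$ of $\cV'$ accounts for $O(q(1+g(w)^-))$ divisors. By (\ref{total}) this gives $O(q^7)$ in all.

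An ordinary curve $G$ has at most $1+6(1-g(G))/\theta$ integral extensions with $a\le1$. If $G$ is a curve of $Z$, one of them is a divisor of $X$, and does not belong to $\cE$. At most $\rho(Z')$ curves of $S$ are not curves of $Z$. By (\ref{curves}), the ordinary curves account for at most $\rho(Z')+O(q^3)$ members of $\cE$. Now (\ref{rho}) gives $\rho(Y)\lesssim q^7$.
\end{proof}

\section{Counting divisors on toroidal models}\label{sec:tor}

In this section $Z$ is a point or $\PP^1$. Put $L=\C(Z)$. Let $F$ be the generic fiber of $X\to Z$, let $r=\dim F$, and let $a$ be the log discrepancy function of $(Y,B)$.

Birkar \cite[Theorem 1.7]{Bir19} proved that a threefold of Fano type with nef anticanonical divisor has an lc $N$-complement, for an absolute $N$. Apply this after a $(-K_Y)$-MMP and pull back. We obtain $B^+\ge0$ on $Y$ with $(Y,B^+)$ lc and $N(K_Y+B^+)\sim0$. Its log discrepancy function $a^+$ is nonnegative, and is at most one on the divisors of $Y$.

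\subsection{A finite list of families}
The geometric generic fiber is a smooth del Pezzo surface, or a $\Q$-factorial terminal Fano threefold of Picard number one. These are bounded \cite{Kaw}. So there are absolute integers $m_0$ and $M$, with $N\mid Mm_0$, such that:
\begin{itemize}
\item a basis $x_0,\dots,x_R$ of $H^0(F,-m_0K_F)$ embeds $F$ in $\PP^R_L$, with $R$ and $\deg F$ bounded;
\item $F$ is cut out by the space $I$ of forms of degree $M$ vanishing on it;
\item every section of $\OO_F(M)$ is given by a form.
\end{itemize}
Let $J$ be spanned by $I$ and an equation of $Mm_0B^+|_F$. The flag $I\subset J$ is an $L$-point $\phi$ of one of finitely many flag varieties $\mathcal H$. It depends on the basis, which is arbitrary for now.

By weak toroidalization \cite[Theorem 1.1]{ADK}, a dominant morphism becomes a toroidal morphism of smooth varieties after projective birational modifications. The interior of the new source maps isomorphically to an open subset of the old one, which can be made to avoid any prescribed proper closed subset.

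Apply this, with Noetherian induction, to the constructible locus in $\mathcal H$ where $V(I)$ is geometrically integral of dimension $r$ and $V(J)$ is a proper closed subset of it. We cover this locus by finitely many subvarieties $S^\circ$, each with the following data:
\begin{itemize}
\item a toroidal morphism $(\cW,\cD)\to(S,\Lambda)$ of projective simple normal crossing pairs, where $S^\circ$ is open in $S\setminus\Lambda$ and its inclusion extends to $S\to\mathcal H$;
\item a morphism $\cW\to\PP^R\times S$ which, over $S^\circ$, identifies $\cW\setminus\cD$ with an open subset of $V(I)\setminus V(J)$;
\item a bihomogeneous form $G_0$ in $x$ and the Pl\"ucker coordinates, which vanishes on $\cD$ and does not vanish identically on any fiber over $S^\circ$.
\end{itemize}

Cover $\cW$ by finitely many open sets $U$ of the following kind. The components of $\cD$ meeting $U$ have equations $z_1,\dots,z_l$. Local equations of the components of $\Lambda$ pull back to units times monomials in the $z_i$, with exponent matrix $A$. There are $y_1,\dots,y_r$, each a unit times a monomial, such that the $\dlog y_i$ form a basis of $\Omega_{\cW/S}(\log)$ on $U$. None of these choices depends on $\epsilon$, so any constant determined by them is absolute.

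\subsection{Cones}
If $Z$ is a point, let $W$ be the fiber of $\cW$ over $\phi$. Put $\Omega=\dlog y_1\wedge\dlog y_2\wedge\dlog y_3$ on each chart, and let $\cE'=\cE$.

If $Z=\PP^1$, extend $\phi$ to $\PP^1\to S$, and fix $P\in\PP^1$ with coordinate $t$. Let $W$ be the normalized main component of $\cW\times_S\PP^1$ over a small neighborhood of $P$. Its boundary consists of the preimages of $\cD$ and $P$. It is the fine saturated base change of a log smooth morphism, so it is toroidal \cite{Kato}. Put $\Omega=\dlog t\wedge\dlog y_1\wedge\dlog y_2$, and let $\cE'$ be the set of all prime divisors of $Y$ lying over $P$.

In both cases $\Omega$ generates the log canonical sheaf of $W$ over $U$. Let $E\in\cE'$ be centered over $U$. Its \emph{weights} are $\omega_i=\ord_E(z_i)$. Its \emph{height} is $e=\ord_E(t)$ if $Z=\PP^1$, and $e=\sum\omega_i$ if $Z$ is a point. Discard the indices with $\omega_i=0$. The cone of $W$ at the center of $E$ is then
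\begin{equation}\label{cone}
\sigma=\{(e,\omega)\in\R_{\ge0}\times\R^l_{\ge0}\mid A\omega=e\kappa\}.
\end{equation}
If $Z=\PP^1$, the integer vector $\kappa$ lists the orders at $P$ of the equations of $\Lambda$; it is not bounded. If $Z$ is a point, we redefine $A=(1,\dots,1)$ and put $\kappa=1$.

The nonzero integer points of $\sigma$ are integral toroidal valuations. Taking residues shows that $\omega$ is determined linearly by the values of the $y_i$, together with that of $t$ if $Z=\PP^1$. In particular $\dim\ker A\le2$.

A toroidal valuation $u$ has $u(\Omega)=0$, so it restricts to a monomial valuation of $L(y)=L(y_1,\dots,y_r)$. The degree $[\C(Y):L(y)]$ is bounded. Hence only $O(1)$ cones of $W$ have a given chart and set of indices, and \emph{only $O(1)$ cones occur in all}.

Write $a=a_s$ with $s\in\omega_{\C(Y)}^{\otimes-m}$, and put $h=s\,\Omega^m\in\C(Y)$. Then
\begin{equation}\label{ah}
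a(v)=v(\Omega)-v(h)/m .
\end{equation}
On $F$, the function $h$ has poles only along the zeros and poles of the $y_i$, and their orders are at most $m$. So each $y_i$ is a ratio of sections of $\OO_F(C)$, and $h$ is a ratio of sections of $\OO_F(Cm)$. By B\'ezout's theorem, $h$ satisfies an equation $\sum_jc_jh^j=0$ of bounded degree, where the $c_j\in L[y]$ have degree $O(m)$. We keep only the nonzero $c_j$.

For every valuation $v$, there are $i\ne j$ with $v(h)=(v(c_i)-v(c_j))/(j-i)$. Thus, along a segment of quasi-monomial valuations $v_\tau$, we have for all but finitely many $\tau$
\begin{equation}\label{slope}
\Big|\frac{d}{d\tau}v_\tau(h)\Big|\le\sum_j\Big|\frac d{d\tau}v_\tau(c_j)\Big| .
\end{equation}

\begin{lem}\label{slices}
Fix an absolute constant $C_1\ge1$. For a positive integer $e$, let $\Sigma_e$ be the set of real points of $\sigma$ of height $e$ with $a\le C_1$. There is an absolute constant $C_2$ such that:

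(1) if $e\ge C_2q$, then $\Sigma_e$ lies in a planar strip of width $O(q)$;

(2) if $e\ge C_2q^2$, then $\Sigma_e$ has diameter $O(q^2)$;

(3) if $e\ge C_2q^3$, then $\Sigma_e$ is empty.
\end{lem}

\begin{proof}
The function $h$ is regular on the interior of $W$ over $U$. So $u\mapsto u(h)$ is concave on $\sigma$, and $a$ is convex. By (\ref{slope}), $a$ is $C$-Lipschitz on each slice of constant height.

We may assume that $\sigma$ has points of positive height. Let $d_0$ be the order of the torsion of $\operatorname{coker}A$. Then $d_0\kappa$ lies in $A(\Z^l)$. So at heights divisible by $d_0$, the integer solutions of $A\omega=e\kappa$ form a translate of $\ker A\cap\Z^l$. We identify them with $\Z^k$, where $k\le2$, compatibly with scaling.

Given $\gamma>0$, let $j$ be the largest multiple of $d_0$ with $C_1j/e<\gamma$. If $\gamma e$ exceeds a large absolute constant, then $j\gtrsim\gamma e$. On the convex set $\Sigma'=(j/e)\Sigma_e$ we have $a<\gamma$.

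For (1) take $\gamma=\epsilon$. Then $\Sigma'$ has no lattice point, so its inradius, and hence its width, is bounded.

Now let $J=C'q$ for a large absolute integer $C'$. An integer solution of $A\omega=e\kappa$ within $O(1/J)$ of $\sigma$ has all $\omega_i>-1$, so it lies in $\sigma$.

For (2) take $\gamma=\epsilon/(2J)$. If $\Sigma'$ has diameter at least $2$ in $\R^k$, it contains a point with one integer coordinate. By Dirichlet's theorem, a multiple of this point, by an integer at most $J$, is within $O(1/J)$ of a lattice point of the same height. At that lattice point $a\le J\gamma+O(1/J)<\epsilon$, a contradiction.

For (3) take $\gamma=\epsilon/(2J^2)$. Simultaneous approximation of any point of $\Sigma'$, with a multiplier at most $J^2$, gives the same contradiction.
\end{proof}

\subsection{Non-toroidal divisors}
For $E\in\cE'$, let $u=u(E)\in\sigma$ be the toroidal valuation with the same height and weights. The formula (\ref{ah}) for $a^+$ involves a function that is a unit on the interior of $W$ over $U$. Therefore
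$$
1\ge a^+(E)=\ord_E^{\log}\Omega+a^+(u)\ge\ord_E^{\log}\Omega .
$$
Here the logarithmic order $\ord_E^{\log}\Omega$ is the log discrepancy of $E$ for the toroidal pair, so it is a nonnegative integer. Note that $u\ne0$. This is clear if $Z=\PP^1$. If $Z$ is a point and $u=0$, then $E$ is exceptional over the smooth interior of $W$, and its log discrepancy there is at least two. Hence
\begin{equation}\label{dichotomy}
\text{either }\ord_E=u,\quad\text{or }\ \ord_E^{\log}\Omega=1\text{ and }a^+(u)=0 .
\end{equation}

\begin{lem}\label{leaves}
We have $a(u(E))\lesssim1$, and each $u$ equals $u(E)$ for $O(q)$ divisors $E\in\cE'$. If $Z=\PP^1$ and $\Sigma\subset\sigma$ is a set of constant height and diameter $\ell$, then $O(q(1+\ell))$ divisors $E\in\cE'$ with cone $\sigma$ have $u(E)\in\Sigma$.
\end{lem}

More precisely, the last assertion concerns the divisors with $\ord_E\ne u(E)$; the toroidal ones will be counted as lattice points.

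\begin{proof}
Let $v=\ord_E\ne u$. After a toroidal modification, $u=k\ord_{D_0}$ for a boundary divisor $D_0$. The center $\Gamma$ of $v$ meets the open stratum of $D_0$, along which the model is smooth. Choose regular parameters $z,g_1,\dots,g_c$ at the generic point of $\Gamma$, with $z$ defining $D_0$. Then $1=v(\Omega)\ge\sum v(g_i)$, and $c\geq1$. So $c=1$ and equality holds. Thus $v$ is the monomial valuation with weights $(k,1)$ in $(z,g_1)$. It depends only on $u$ and $\Gamma$.

Let $v_\tau$ have weights $(k,\tau)$ for $0\le\tau\le1$. Each $v_\tau(c_j)$ is nondecreasing, since $c_j$ is regular on the interior. Put $G=\prod c_j$. By (\ref{ah}) and (\ref{slope}),
$$
\epsilon\le a(u)=a(v)-1+\frac{v(h)-u(h)}m\le\frac{v(G)-u(G)}m .
$$

The first paragraph also applies to $v|_{L(y)}$ on a toric model of $L(y)$. So this restriction is determined by $u$ and a prime divisor of the torus orbit attached to $u$. The multiplicity of the initial form $\operatorname{in}_uG$ along that divisor is at least $v(G)-u(G)$.

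Let $\nu(u)$ be the number of non-monomial irreducible factors of $\operatorname{in}_uG$, counted with multiplicity. If $Z=\PP^1$, the initial form is homogeneous and $u(t)>0$, so each such factor involves some $y_i$. In both cases, then, $\nu(u)$ is at most the sum of the widths of $\operatorname{in}_uG$ in the variables $y_i$, which is $O(m)$. It follows that $a(u)\lesssim1$. It also follows that there are at most $q\nu(u)/m$ possibilities for $v|_{L(y)}$, each with $O(1)$ extensions to $\C(Y)$.

Let $Z=\PP^1$, and fix the values of $t$ and $y_2$. The value of $G$ is a concave function of the value of $y_1$. Its slope drops at each point by the $y_1$-width of the initial form there, so these widths add up to at most $\deg G$. The same holds with $y_1$ and $y_2$ exchanged. The integer points of $\Sigma$ lie in $O(1+\ell)$ rows and columns. Hence $\sum_{u\in\Sigma}\nu(u)\lesssim m(1+\ell)$, which proves the last assertion.
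\end{proof}

We fix $C_1$ with $a(u(E))\le C_1$, and use it in Lemma \ref{slices}. Recall that a set of diameter $\ell$ in a planar strip of width $\ell'$ has $O((1+\ell)(1+\ell'))$ lattice points.

\section{Bounding the Picard numbers II: $\dim Z=0$}

\begin{proof}[Proof of Theorem \ref{main} when $\dim Z=0$]
Fix one of the $O(1)$ cones. Its slice of height $e$ has diameter $O(e)$. By Lemma \ref{slices}, the number of its integer points with $a\le C_1$ is
$$
\lesssim\sum_{e<C_2q}e^2+\sum_{e<C_2q^2}qe+\sum_{e<C_2q^3}q^3\lesssim q^6 .
$$
By Lemma \ref{leaves}, each of them accounts for $O(q)$ members of $\cE$. So $\rho(Y)\lesssim q^7$ by (\ref{rho}).
\end{proof}

\section{Bounding the Picard numbers III: $\dim Z=1$}

Here the slices of the cones have no a priori bound, and infinitely many fibers have to be considered. Both problems are solved by choosing the basis $x_0,\dots,x_R$ well. We start with a threshold estimate on the generic fiber.

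\begin{lem}\label{threshold}
There is an absolute rational $c_0>0$ with the following property. Let $F$ be a smooth del Pezzo surface over an algebraically closed field of characteristic zero. Let $B,D\sim_\Q-K_F$ be effective, with $(F,B)$ $\epsilon$-lc. Then $(F,B+c_0\epsilon^2D)$ is klt.
\end{lem}

\begin{proof}
It suffices to show that $(F,(1+\tau)B)$ is klt for some $\tau\gtrsim\epsilon^2$. Indeed, this gives $a(E,F,B)\gtrsim\epsilon^2a(E,F,0)$, while $\ord_ED\lesssim a(E,F,0)$ because $D$ has bounded multiplicities.

Push $B$ forward to $\PP^2$ or $\PP^1\times\PP^1$; the pullback of its image is at least $B$. So we may work on an affine plane, with $B=\frac1m\Div(f)$ and $\deg f\le4m$. Suppose that $(1+\tau)B$ is not klt for a rational $0<\tau\le\epsilon/2$. We show that $\tau\gtrsim\epsilon^2$.

The coefficients of $(1+\tau)B$ are less than one, so we may assume that the origin is a non-klt center. Choose general linear coordinates $x,y$, so that $f$ is monic in $y$. In the tree over $\ord_{x=0}$, the log discrepancy for $B$ is
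$$
a(v_{\alpha,r})=1+r-v_{\alpha,r}(f)/m .
$$
For some integral $\alpha$ and some $r>0$ we have $1+r\le(1+\tau)v_{\alpha,r}(f)/m$. Fix $\alpha$ and take the least such $r$. Then $r\ge\frac18$ and $a(v_{\alpha,r})\le\tau(1+r)$.

Let $\alpha_i$ be the distinct roots of $f$, and let $b_i\le1-\epsilon$ be their multiplicities divided by $m$. By minimality of $r$, the roots in the closed disc of $v_{\alpha,r}$ have total mass $\mu\ge1-\tau$. The product $\prod_{i\ne j}(\alpha_i-\alpha_j)^{m^2b_ib_j}$ is a nonzero polynomial in $x$ of degree at most $16m^2$. Hence
$$
\sum_{i\ne j}b_ib_j\ord(\alpha_i-\alpha_j)\le16 .
$$
If $\alpha_1$ is the heaviest root in the disc, this gives $r\mu(\mu-b_1)\le16$. Therefore
$$
\epsilon\le1-b_1\le\tau+32/r,\quad\text{and so}\quad\epsilon\le1-b_1\le64/r .
$$
The same argument shows that the disc of $v_{\alpha,r/2}$ has mass at most $1+64/r$. Thus $r'\mapsto a(v_{\alpha_1,r'})$ is $(64/r)$-Lipschitz for $r'\ge r/2$.

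If $r\ge128$, then $b_1\ge\frac12$, so $\beta=\alpha_1$ has at most $8$ conjugates. If $r<128$, we use instead that the disc has at most $8$ conjugates over $\C((x))$; averaging gives a center $\beta$ of degree at most $8$. In both cases $\beta$ has ramification index $e_0\le8$, and $r'\mapsto a(v_{\beta,r'})$ is $(512/r)$-Lipschitz for $r'\ge r/2$.

Put $J=1024/(r\epsilon)\ge1$. Choose integers $1\le j\le J$ and $k$ with $|je_0r-k|\le1/J$. The valuation $je_0\,v_{\beta,k/(je_0)}$ is integral, so
$$
\epsilon\le8J\tau(1+r)+\epsilon/2 .
$$
Since $r\ge\frac18$, this gives $\tau\gtrsim\epsilon^2$.
\end{proof}

By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model $Y_1\to X$ extracting exactly the vertical members of $\cE$. The generic fiber of $f\colon Y_1\to\PP^1$ is still $F$, and $B$ and $B^+$ are effective on $Y_1$. Let $\Phi$ be the fiber class, and put $c=c_0\epsilon^2<1$.

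Let $D\sim_\Q-K_{Y_1}+\beta\Phi$ be effective. For each $P$, choose a component $E_P$ of $f^*P$, of multiplicity $e_P$. By Lemma \ref{threshold}, we may apply Lemma \ref{cbf} to $(1-c)B+cD$. This gives
\begin{equation}\label{budget}
\sum_P\frac{\ord_{E_P}D}{e_P}\le\frac2c+\beta .
\end{equation}

\begin{lem}\label{sections}
For some integer $0\le\beta\lesssim q^2$, the sections of $-m_0K_{Y_1}+\beta\Phi$ span $H^0(F,-m_0K_F)$ over $L$.
\end{lem}

\begin{proof}
Take a log resolution $V\to Y_1$. Let $\Theta$ be the sum of the horizontal exceptional divisors and the strict transform of the horizontal part of $(1+c)B$. Then $(V,\Theta)$ is lc. For $k$ sufficiently divisible, the direct image of $\OO_V(k(K_{V/\PP^1}+\Theta))$ is weakly positive by \cite[Theorem 1.1]{Fuj}. On $\PP^1$ this means that it is globally generated.

Since $(F,(1+c)B|_F)$ is klt, the generic stalk of this sheaf is $H^0(F,-kcK_F)$. Its sections push forward to sections of $k(-cK_{Y_1}+2\Phi)$. Taking $k$ large and a general section, we obtain an effective $D\sim_\Q-K_{Y_1}+\frac2c\Phi$ such that $(F,(m_0+1)D|_F)$ is klt.

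The divisor $(m_0+1)D+\Phi$ is big, because $D$ is effective and ample on $F$. By Kodaira's lemma it is $\Q$-linearly equivalent to an ample divisor plus some $D'\ge0$ with $(F,D'|_F)$ klt. Hence, for $\beta_0=\lceil2(m_0+1)/c\rceil+1$, the divisor
$$
H=(-m_0K_{Y_1}+\beta_0\Phi)-K_{Y_1}-D'
$$
is ample. On a log resolution $\pi\colon V'\to Y_1$, Kawamata--Viehweg vanishing gives $H^1(V',K_{V'}+\lceil\pi^*H\rceil)=0$. So the direct image $\mathcal F$ of this line bundle on $\PP^1$ has $H^1=0$, and $\mathcal F(1)$ is globally generated. Finally $\mathcal F$ is a subsheaf of full rank of $f_*\OO(-m_0K_{Y_1}+\beta_0\Phi)$. Take $\beta=\beta_0+1$.
\end{proof}

Choose the basis $x_0,\dots,x_R$ of Section \ref{sec:tor} among these sections. For $P\in\PP^1$, let $d_P$ be the largest ratio $\omega_i/e$ of a weight to the height, over all components of $f^*P$. It is zero if all weights vanish.

\begin{lem}\label{height}
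We have $\sum_Pd_P\lesssim q^2$.
\end{lem}

\begin{proof}
Put $\mathcal G=f_*\OO(M(-m_0K_{Y_1}+\beta\Phi))$. A subsheaf $\OO(\mu)\subset\mathcal G$ with $\mu\ge0$ gives a divisor containing $\mu$ fibers. So $\mu\lesssim q^2$ by (\ref{budget}). As $\mathcal G$ has bounded rank, $\deg\mathcal G\lesssim q^2$.

Let $\mathcal I\subset\mathcal J$ be the subbundles defined by $\phi$ in the trivial bundle $\mathcal T$ of forms of degree $M$. Then $\mathcal T/\mathcal I$ is a subsheaf of full rank of $\mathcal G$. Similarly $\mathcal T/\mathcal J$ is a subsheaf of full rank of $\mathcal G/\mathcal L$, where $\mathcal L$ is the saturated line subbundle defined by $B^+$. Since $B^+$ is effective, $\deg\mathcal L\ge0$. So both quotients have degree $O(q^2)$, and the Pl\"ucker coordinates $p$ of $\phi$ are coprime binary forms of degree $O(q^2)$.

Consequently $G_0(x,p)$ is a nonzero section of $-kK_{Y_1}+\beta'\Phi$ with $k\lesssim1$ and $\beta'\lesssim q^2$. Multiplying by $x_0$ if necessary, we may assume $k>0$. The form $G_0$ vanishes on $\cD$, and $x$ and $p$ are regular on $Y_1$. So every weight of a fiber component $E$ is at most $\ord_EG_0(x,p)$. Now apply (\ref{budget}) to $\frac1k\Div G_0(x,p)$.
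\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\dim Z=1$]
The horizontal members of $\cE$ give curves on a crepant terminal model of the geometric generic fiber. By Remark \ref{bie} there are $O(q^3)$ of them.

Call $P$ \emph{special} if $f^*P$ has a multiple component, or if some valuation over $P$ has $a^+=0$. Apply Lemma \ref{cbf} to $B$, and to $(1-\gamma)B^++\gamma B$ with $\gamma\to0$. We find that there are at most six special points.

For any $P$, the points $u(E)$ of height $e$ in a given cone form a subset of $\Sigma_e$ of diameter $O(d_Pe)$. We count the toroidal divisors as lattice points, and the others by Lemma \ref{leaves}.

\textbf{Case 1: $P$ is special.} Here $d_P\lesssim q^2$ by Lemma \ref{height}. By Lemma \ref{slices}, the number of components over $P$ is
$$
\lesssim\sum_{e<C_2q}\big((q^2e)^2+q\cdot q^2e\big)+\sum_{e<C_2q^2}q\cdot q^2e+\sum_{e<C_2q^3}q\cdot q^2\lesssim q^7 .
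$$

\textbf{Case 2: $P$ is not special and $d_P>0$.} All heights equal one, so $d_P$ is an integer and $1\le d_P\lesssim q^2$. There are $O(d_P^2+qd_P)$ components over $P$. By Lemma \ref{height}, these points contribute $O(q^4)$ in all.

\textbf{Case 3: $P$ is not special and $d_P=0$.} The centers of the components are not contained in $\cD$, so $\phi(P)\notin\Lambda$. Hence the fiber of $W$ over $P$ is smooth and connected, and it defines $u(E)$ for every component $E$. Since $P$ is not special, (\ref{dichotomy}) gives $\ord_E=u(E)$. So $f^*P$ is irreducible, and no member of $\cE$ lies over $P$.

Adding up and using (\ref{rho}), we get $\rho(Y)\lesssim q^7$. This was the last case of Theorem \ref{main}.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{thm}\label{example}
For each $n\ge2$ there is $c_n>0$ such that, for every $\epsilon\in(0,1]$, some $n$-dimensional toric $\epsilon$-lc weak log Fano pair $(X,\Delta)$ has $\rho(X)\ge c_n\epsilon^{-(2^n-1)}$.
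\end{thm}

\begin{proof}
Put $q=\lfloor1/\epsilon\rfloor$, which we may assume to be large. Let $u_1=q$ and $u_{i+1}=u_i(u_i+1)$, so that $u_i=q+\sum_{j<i}u_j^2$. For $k\in\R^n$, put $k_{n+1}=0$ and
$$
a(k)=\frac1q\max_{1\le i\le n+1}\Big(k_i-\sum_{j<i}u_jk_j\Big).
$$
If $a(k)\le0$, the first $n$ forms give $k_i\le0$ for all $i$, and then the last one gives $k=0$. Hence $a\ge1/q$ on $\Z^n\setminus\{0\}$. The set $Q=\{a\le1\}$ is a lattice simplex. Its vertices are $(u_1,\dots,u_n)$ and the points $(u_1,\dots,u_{i-1},-1,0,\dots,0)$ for $1\le i\le n$.

Start with the fan over the faces of $Q$, and make a star subdivision at each primitive lattice point $w\in Q$. We obtain a projective simplicial toric variety $X$ whose rays are generated exactly by these points. Put $\Delta=\sum_w(1-a(w))D_w\ge0$. The log discrepancy of a toric valuation is given by $a$, so $(X,\Delta)$ is $\frac1q$-lc. Since $a$ is convex, linear on each cone, and positive away from the origin, $-(K_X+\Delta)$ is nef and big.

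Consider the integer points with
$$
q/2<k_1\le q,\qquad u_ik_i/2<k_{i+1}\le u_ik_i\quad(1\le i<n),\qquad\gcd(k_1,k_2)=1 .
$$
They are primitive and lie in $Q$. The number of choices for $(k_1,k_2)$ is at least $\lfloor q/2\rfloor\sum_{q/2<k\le q}\varphi(k)$, where $\varphi$ is Euler's function. This has order $q^3$. For $i\ge3$, the number of choices for $k_i$ has order $q^{2^{i-1}}$. So the number of rays, which is $\rho(X)+n$, is at least a positive constant times $q^{2^n-1}$.
\end{proof}

\begin{remark}
The convex hull of the primitive lattice points of $Q$ defines a $\frac1q$-lc toric Fano variety. Each of these points gives a divisor of log discrepancy at most one on or over it. So the exponent in the second inequality of (\ref{maineq}) is optimal even when $\Delta=0$ and $-K_X$ is ample.
\end{remark}

The examples have the largest possible order for $n=2$ by \cite{Bie1}, and for $n=3$ by Theorem \ref{main}. To go further by our method, one would need an analogue of Theorem \ref{odd} for Fano fibers of higher dimension.

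\begin{q}\label{question}
Let $n\ge4$. Is there a constant $C_n$ such that every $n$-dimensional $\epsilon$-lc weak log Fano pair satisfies $\rho(X)\le C_n\epsilon^{-(2^n-1)}$?
\end{q}

\end{document}
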